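# The Kondo Hamiltonian without ultraviolet cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the scaling limit of the antiferromagnetic Kondo model, for every impurity spin and every number $K$ of channels. Suppose the cutoff $\Lambda$ tends to infinity and the coupling $\lambda$ to zero in such a way that the Kondo temperature, an explicit multiple of $\Lambda\lambda^{K/2}e^{-1/\lambda}$, converges. Then the Hamiltonians, minus their ground-state energies, converge in the norm resolvent sense. The limit is independent of the shape of the cutoff, and it is interacting exactly when the limiting temperature is positive. The proof extends Lampart's factorisation method for subcritical models to a critical, asymptotically free one.

**Contents.** 1 Introduction · 2 Construction of the Hamiltonian · 3 Construction of $T$ · A Products and scaling in $\mathcal K$ · B Operator bounds

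## 1 Introduction

The Kondo model describes a spin coupled at a single point to a Fermi sea [13]. It is the standard model of a magnetic impurity in a metal, and a basic example of asymptotic freedom and of a dynamically generated energy scale [19].

Let $S=(S^1,S^2,S^3)$ be the matrices of spin $\mathfrak s\in\{\frac12,1,\dots\}$. Let $\mathcal F$ be the fermionic Fock space over $L^2(\mathbb R_+)\otimes\mathbb C^{\mathcal I}$, where $\mathcal I=\{\pm\}\times\{1,2\}\times\{1,\dots,K\}$ labels particle or hole, electron spin, and channel. On $\mathcal H=\mathbb C^{2\mathfrak s+1}\otimes\mathcal F$, the Hamiltonian with cutoff $\chi_\Lambda(k)=\chi(k/\Lambda)$ is
$$
H_{\Lambda,\lambda}=H_0+\lambda\,S\cdot J_\Lambda,\qquad H_0=\mathrm d\Gamma(k),\qquad J^a_\Lambda=\sum_{\alpha,\beta,m}\psi^*_{\alpha m}\mathsf t^a_{\alpha\beta}\psi_{\beta m}. \tag{1.1}
$$
Here $2\mathsf t^a$ are the Pauli matrices and $\psi_{\alpha m}=a_{+\alpha m}(\chi_\Lambda)+a^*_{-\alpha m}(\chi_\Lambda)$. The interaction is bounded for $\Lambda<\infty$. For $\Lambda=\infty$ it is not an operator.

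The physical theory of the model rests on the hypothesis that (1.1) has a universal, interacting limit as $\Lambda\to\infty$ and $\lambda\to0^+$. Our aim is to prove this.

The starting point is an idea of Lampart [14] for polaron models. He writes the Hamiltonian, up to a bounded remainder, as $(1-G_T)^*(H_0+T)(1-G_T)$. The auxiliary operator $T$ approximately solves a nonlinear equation, and it is built from normal-ordered kernels from which the divergent local parts are removed. The ultraviolet limit is then taken in $T$. In [14] a finite iteration suffices. For the Kondo model it does not, and we solve an equation for $T$ exactly, one scale at a time.

### 1.1 Ultraviolet scaling

Let $U_L$ be the second quantisation of $f\mapsto L^{-1/2}f(\cdot/L)$. Then $U_LH_0U_L^*=H_0/L$ and
$$
L\,U_LH_{\Lambda,\lambda}U_L^*=H_{L\Lambda,\lambda}. \tag{1.2}
$$
The coupling is unchanged, so the scaling is critical. The $n$-th order of the ground-state energy scales as $\Lambda\lambda^n$, which diverges for every $n$ in our regime.

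Formal perturbation theory [1, 3, 15] predicts that the effective coupling at time scale $e^t$ obeys $\dot g=g^2-\frac K2g^3+\dots$. It becomes of order one at the Kondo temperature
$$
T_{\rm K}(\Lambda,\lambda):=c_\chi\,\Lambda\,\lambda^{K/2}e^{-1/\lambda},\qquad \log c_\chi:=\int_0^\infty\big(\chi(k)^2-1(k\le1)\big)\frac{\mathrm dk}k . \tag{1.3}
$$

### 1.2 Main result

**Assumption 1.1.** The function $\chi:\mathbb R_+\to\mathbb R$ is bounded and measurable, $\int k\chi(k)^2\mathrm dk<\infty$, and $|\chi(k)-1|\le Ck^\theta$ for some $C,\theta>0$.

We may assume $\theta\le\frac14$. The sharp cutoff $1(k\le1)$ is allowed. So is the half-filled nearest-neighbour band on $\mathbb Z^d$, $d\ge3$, for which $\chi^2$ is the density of states divided by its value at the Fermi level.

**Theorem 1.2.** *For all $\mathfrak s$ and $K$ there are self-adjoint operators $H_M$, $M\ge0$, on $\mathcal H$ with $\inf\sigma(H_M)=0$, where $H_0$ is the free Hamiltonian, that have the following properties.*

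1) *Let $\chi$ satisfy Assumption 1.1. If $\Lambda_n\to\infty$, $\lambda_n>0$ and $T_{\rm K}(\Lambda_n,\lambda_n)\to M\in[0,\infty)$, then*
$$
H_{\Lambda_n,\lambda_n}-\inf\sigma(H_{\Lambda_n,\lambda_n})\longrightarrow H_M
$$
*in the norm resolvent sense.*

2) *The map $M\mapsto H_M$ is injective and norm resolvent continuous, and $LU_LH_MU_L^*=H_{LM}$.*

3) *For $M>0$, $\Psi\in D(H_M)$ and every matrix $Z$ on $\mathbb C^{2\mathfrak s+1}$,*
$$
\lim_{E\to\infty}\log E\,\big\|1(H_0>E)Z\Psi\big\|^2=\frac K2\sum_{a=1}^3\|ZS^a\Psi\|^2 .
$$
*The convergence is uniform on sets bounded in the graph norm of $H_M$.*

The proof is given in Section 2. For $Z=1$ the limit in 3) is $\frac K2\mathfrak s(\mathfrak s+1)\|\Psi\|^2$. Hence $D(H_M)\cap D(H_0^\epsilon)=\{0\}$ for all $M,\epsilon>0$, although the bare coupling tends to zero.

Norm resolvent convergence also controls energies below $T_{\rm K}$, where the effective coupling is not small. At fixed bandwidth this gives universality of the magnetisation curve.

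**Corollary 1.3.** *Let $e_\lambda(B)=\inf\sigma(H_{1,\lambda}-BS^3)$ and $T_{\rm K}=T_{\rm K}(1,\lambda)$. For all $x\in\mathbb R$,*
$$
\lim_{\lambda\to0^+}\frac{e_\lambda(xT_{\rm K})-e_\lambda(0)}{T_{\rm K}}=f(x):=\inf\sigma(H_1-xS^3).
$$
*The concave function $f$ does not depend on $\chi$. Wherever it is differentiable, the magnetisation $-e'_\lambda(xT_{\rm K}\pm0)$ converges to $-f'(x)$. Moreover $-f'(x)<\mathfrak s$, and $-f'(x)\to\mathfrak s$ as $x\to\infty$.*

To our knowledge, neither the existence of this limit nor formula (1.3) had been proved. The scaling picture goes back to [1, 3, 4] and was confirmed by Wilson with a combination of numerical and perturbative methods [19]. The Bethe ansatz [5, 18] solves a model with a special regularisation, and its agreement with (1.1) is an instance of the universality hypothesis. Renormalisability has even been disputed [16].

In the mathematical literature, Benfatto, Gallavotti and Jauslin [7] study a hierarchical version of the model. The Hamiltonian constructions [2, 14] handle many divergent orders, but require subcritical scaling. Point interactions in the plane [9] are critical and asymptotically free, but have no pair creation. The Gross–Neveu model is asymptotically free and has been constructed at the level of Euclidean correlation functions [10, 11, 12].

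Besides [14], we borrow the following ideas. Equation (2.2) is an operator form of Polchinski's equation [17], familiar from two-body scattering [8]; a continuous spectral flow for infrared problems appears in [6]. Merging interaction vertices that are close in imaginary time is due to Anderson, Yuval and Hamann [4]. The splitting into relevant, marginal and irrelevant terms, with a shooting argument for the relevant one, is standard in constructive renormalisation [11, 12].

**Remark 1.4.** Model (1.1) is particle–hole symmetric, and we use this. We work at zero temperature. We do not determine the infrared behaviour of $H_M$, or identify $f$ with the Bethe ansatz formula.

### 1.3 Notation

We set $\mathfrak c=\mathfrak s(\mathfrak s+1)$ and $N=|\mathcal I|=4K$. The involution $i\mapsto\bar i$ of $\mathcal I$ exchanges $+$ and $-$. Both $a_i(f)$ and $a_i^*(f)$ are taken to be linear in $f$, and their norm is $\|f\|_{L^2}$.

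We fix one function satisfying Assumption 1.1. From now on $\chi$ denotes either this function or the sharp cutoff, and $m_0\ge1$ is a bound for both. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on the fixed function and on $\mathfrak s,K,M$, but not on $\Lambda,\lambda$.

## 2 Construction of the Hamiltonian

We reduce Theorem 1.2 to bounds on an auxiliary operator, which are proved in Section 3.

The factorisation in [14] comes from the identity
$$
H_0+a+a^*=(1-G_T)^*(H_0+T)(1-G_T)-T-a(H_0+T)^{-1}a^*,\qquad G_T=-(H_0+T)^{-1}a^*.
$$
One chooses $T$ so that the last two terms add up to a number and a bounded operator. We use a version of this in which $G$ only removes energies above $1/\tau$, and which has no remainder.

Put $A=H_0+1$ and
$$
r(x)=\frac1{1+x},\qquad \phi(x)=\sqrt\kappa\,e^{-x/2}r(x),\qquad \Phi(x)=\int_0^x\phi^2,
$$
with $\kappa$ chosen so that $\Phi(\infty)=1$. The function $\phi^2$ is the Laplace transform of $\rho(s)=\kappa(s-1)_+e^{1-s}$. Hence
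$$
\int\rho(s)s^{-1}\mathrm ds=1,\qquad \int\rho(s)s^{-2}\mathrm ds=\int_0^\infty k\phi(k)^2\mathrm dk=:\kappa_1. \tag{2.1}
$$
Let $\phi_\tau=\phi(\tau A)$, $C_\tau=\int_0^\tau\phi_s^2\,\mathrm ds$ and $\bar C_\tau=A^{-1}-C_\tau$. Since $\phi(x+y)^2\le e^{-y}\phi(x)^2$, we have $\bar C_\tau=\phi_\tau D_\tau\phi_\tau$, where $D_\tau$ is a function of $A$ with $0<D_\tau\le A^{-1}$.

For a bounded symmetric operator $V$, consider the Riccati equation
$$
W_\tau=V-\int_0^\tau W_s\phi_s^2W_s\,\mathrm ds. \tag{2.2}
$$
It has a unique maximal solution in the bounded operators, and this solution is symmetric. We set
$$
T_\tau=\phi_\tau W_\tau\phi_\tau,\qquad X_\tau=(1-C_\tau W_\tau)\phi_\tau .
$$
We will see that $1-C_\tau W_\tau$ is the inverse of $1-G_\tau$, where $G_\tau=-C_\tau V$.

**Lemma 2.1.** *As long as the solution exists, we have on $D(A)$*
$$
X_\tau^*(A+V)=(1+T_\tau D_\tau)A\phi_\tau. \tag{2.3}
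$$
*If $\|T_\tau\|<1$, then $A+V$ has the bounded, positive inverse*
$$
(A+V)^{-1}=X_\tau(D_\tau^{-1}+T_\tau)^{-1}X_\tau^*+\int_0^\tau X_sX_s^*\,\mathrm ds. \tag{2.4}
$$

*Proof.* For $s\le\tau$ we have
$$
W_\tau=W_s\big(1-(C_\tau-C_s)W_\tau\big), \tag{2.5}
$$
because the difference $\Delta_\tau$ of the two sides solves $\dot\Delta=-\Delta\phi_\tau^2W_\tau$ with $\Delta_s=0$.

Take $s=0$ and drop the index $\tau$. Then (2.5) and its adjoint read $(1+VC)W=V=W(1+CV)$. Hence $(1+VC)^{-1}=1-WC$ and
$$
A+V=(1+VC)(1+W\bar C)A .
$$
Multiplying by $X^*=\phi(1-WC)$ gives (2.3).

If $\|T\|<1$, then $1+TD$ is invertible. So is $1+W\bar C$, and $\bar C(1+W\bar C)^{-1}=\phi(D^{-1}+T)^{-1}\phi$. Now use
$$
A^{-1}(1+W\bar C)^{-1}=C+(1-CW)\bar C(1+W\bar C)^{-1}
$$
and $\partial_\tau(C-CWC)=XX^*$ to obtain (2.4). ∎

We will find $\tau\|T_\tau\|\lesssim1/|\log\tau|$. This bound is not integrable with respect to $\mathrm d\tau/\tau$, but its square is. The next lemma shows that this is enough.

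**Lemma 2.2.** *Let $W,W'$ be solutions with initial values $V,V'$. Suppose $\int_0^\tau u\|T_u\|^2\mathrm du$ and $\int_0^\tau u\|T'_u\|^2\mathrm du$ are at most $I$. Then, with constants depending only on $I$,*
$$
\|X_\tau-\phi_\tau\|^2\lesssim\int_0^\tau u\|T_u\|^2\mathrm du,\qquad \|X_\tau-X'_\tau\|^2\lesssim\int_0^\tau u\|T_u-T_u'\|^2\mathrm du .
$$
*The solution $W$ cannot blow up while $\int_0^\tau u\|T_u\|^2\mathrm du$ stays bounded.*

*Proof.* As $\phi$ is decreasing, $Y_s=\phi_s^{-1}(1-(C_\tau-C_s)W_\tau)\phi_\tau$ is bounded for $0\le s\le\tau$. We have $X_\tau=\sqrt\kappa\,Y_0$, and $\phi_uW_\tau\phi_\tau=T_uY_u$ by (2.5). Monotonicity of $\phi$ also gives
$$
\big(\phi_s^{-1}(C_\tau-C_s)\big)^2=2\int_s^\tau\phi_u^2\int_s^u\phi_{u'}^2\phi_s^{-2}\,\mathrm du'\,\mathrm du\le2\int_s^\tau u\,\phi_u^2\,\mathrm du .
$$
Apply this inequality to the ranges of $W_\tau\phi_\tau$ and $(W_\tau-W_\tau')\phi_\tau$:
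$$
\|Y_s-\phi_s^{-1}\phi_\tau\|^2\le2\int_s^\tau u\|T_uY_u\|^2\mathrm du,\qquad \|Y_s-Y_s'\|^2\le2\int_s^\tau u\|T_uY_u-T'_uY'_u\|^2\mathrm du .
$$
Grönwall's inequality gives first $\|Y_s\|^2\le2e^{4I}$, and then both bounds. The last claim follows from $\dot W_\tau=-VX_\tau X_\tau^*V$. ∎

All the information on the Kondo model that we need is in the following statement, proved in Section 3.3. By Lemma B.1, the norm limit $\mathcal J^a_\tau=\lim_{\Lambda\to\infty}\tau\phi_\tau J_\Lambda^a\phi_\tau$ exists and is bounded uniformly in $\tau\in(0,1]$.

**Proposition 2.3.** *There is $M_0>0$ such that for each $M\in[0,M_0]$ there are bounded operators $T_\tau$, $0<\tau\le1$, with $\|T_1\|<1$ and the following properties.*

a) *Let $\Lambda_n\to\infty$ and $T_{\rm K}(\Lambda_n,\lambda_n)\to M$, with either cutoff. There are $E_n\in\mathbb R$ such that, for large $n$, equation (2.2) with $V_n=\lambda_nS\cdot J_{\Lambda_n}+E_n$ has a solution on $[0,1]$, and*
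$$
\tau\|T_{n,\tau}\|\lesssim(1+|\log\tau|)^{-1},\qquad \lim_{n\to\infty}\|T_{n,\tau}-T_\tau\|=0 .
$$

b) *If $M=0$, then $T_\tau=0$. If $M>0$, there are numbers $g_\tau$ and $z_\tau=O(g_\tau)$, with $g_\tau|\log\tau|\to1$ as $\tau\to0$, such that*
$$
\tau T_\tau=g_\tau S\cdot\mathcal J_\tau+z_\tau\,\tau A\phi_\tau^2+O(g_\tau^2).
$$

*Proof of Theorem 1.2.* **Part 1).** Let $M\le M_0$. By Proposition 2.3, Lemma 2.2 and dominated convergence, $X_{n,\tau}$ converges in norm, uniformly in $\tau$. Its limit $X_\tau$ is uniformly bounded, and $\|X_\tau-\phi_\tau\|\to0$ as $\tau\to0$. By (2.4), $(A+V_n)^{-1}$ converges in norm to
$$
R=X_1(D_1^{-1}+T_1)^{-1}X_1^*+\int_0^1X_sX_s^*\,\mathrm ds\ge0 .
$$
By Lemma 2.2, $R$ depends only on the family $T_\tau$. It is therefore the same for all sequences and for both cutoffs.

If $R\Psi=0$, then $X_s^*\Psi=0$ for almost all $s$. Since $X_s^*\Psi\to\sqrt\kappa\,\Psi$ as $s\to0$, we get $\Psi=0$. So $R^{-1}$ is self-adjoint, and it is the norm resolvent limit of $A+V_n$. Also $\inf\sigma(A+V_n)=\|(A+V_n)^{-1}\|^{-1}\to\|R\|^{-1}$. This proves convergence to
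$$
H_M:=R^{-1}-\|R\|^{-1}.
$$
For $M=0$, comparison with $V'=0$ gives $R=A^{-1}$, so the limit is $H_0$.

For general $M$, apply this result to $\Lambda_n/L$ with $L$ large and fixed, and use (1.2). The limit always agrees with the one for the sharp cutoff, so it is independent of $\chi$.

**Part 3).** By (1.2) we have $LU_LH_MU_L^*=H_{LM}$, so we may assume $0<M\le M_0$. Let $\|R^{-1}\Psi\|\le1$. All errors below are uniform in such $\Psi$.

Put $\Theta_\tau=\tau A\phi_\tau$ and $\omega_\tau=D_\tau A\phi_\tau$, so that $\|\omega_\tau\|\le\sqrt\kappa$ and $\phi_\tau\omega_\tau=1-\Phi(\tau A)$. Multiply (2.3) by $(A+V_n)^{-1}$ and let $n\to\infty$. This gives
$$
\Theta_\tau\Psi+\tau T_\tau\omega_\tau\Psi=\tau X_\tau^*R^{-1}\Psi=O(\tau),
$$
which plays the role of the interior boundary condition in [14]. It shows that $\|\Theta_\tau\Psi\|\lesssim g_\tau$. The term with $z_\tau$ in Proposition 2.3 contributes $z_\tau\phi_\tau\omega_\tau\Theta_\tau\Psi=O(g_\tau^2)$, and so
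$$
\Theta_\tau\Psi=-g_\tau S\cdot\mathcal J_\tau\,\omega_\tau\Psi+O(g_\tau^2). \tag{2.6}
$$
With $\Xi(y)=\kappa_1^{-1}\int_0^yk\phi(k)^2\mathrm dk$, the spectral theorem gives
$$
\int_0^{1/E}\|Z\Theta_\tau\Psi\|^2\frac{\mathrm d\tau}\tau=\kappa_1\langle Z\Psi,\Xi(A/E)Z\Psi\rangle . \tag{2.7}
$$
In particular $\|1(A>E)\Psi\|^2\lesssim1/\log E$. Up to an error $o(g_\tau)$, we may thus replace $\Psi$ on the right of (2.6) by $P\Psi$, where $P=1(A\le\tau^{-1/2})$.

Next, normal order the expression
$$
\tau^2PJ_\Lambda^a\phi_\tau^2J_\Lambda^bP=\tau^2\int\rho(s)\,PJ_\Lambda^ae^{-\tau sA}J_\Lambda^bP\,\mathrm ds .
$$
Each contraction is $O(1/\tau)$ and tends to $1/(\tau s)$ as $\Lambda\to\infty$. Because of $P$, each uncontracted operator is restricted to $k\le\tau^{-1/2}$ and has norm $O(\tau^{-1/4})$. So only the fully contracted term survives as $\tau\to0$. Using (2.1) and $\|\Phi(\tau A)P\|\to0$, we get
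$$
P\omega_\tau\mathcal J^a_\tau\mathcal J^b_\tau\omega_\tau P=\tfrac K2\kappa_1\delta^{ab}P+o(1).
$$
Together with (2.6) and (2.7), this yields
$$
\log E\,\langle Z\Psi,\Xi(A/E)Z\Psi\rangle\to\tfrac K2\sum_a\|ZS^a\Psi\|^2 .
$$
Part 3) follows, since for every $\epsilon\in(0,1)$
$$
\Xi(A/E^{1+\epsilon})-O(E^{-\epsilon})\le1(A>E)\le\Xi(A/E^{1-\epsilon})+O(E^{-\epsilon}).
$$

**Part 2).** Covariance was noted above, and continuity follows from 1) by a diagonal argument. By 3), $H_M\ne H_0$ for $M>0$. If $H_M=H_{LM}$ with $0<L<1$, then $H_M=H_{L^nM}\to H_0$, which forces $M=0$. ∎

*Proof of Corollary 1.3.* Apply (1.2) with $L=1/T_{\rm K}$, and Theorem 1.2 with $M=1$. Norm resolvent convergence persists after adding $-xS^3$. The operators are uniformly bounded below, so the infima of their spectra converge. The derivatives converge by concavity. As $x\to\infty$ we have $f(x)/x=\inf\sigma(H_{1/x}-S^3)\to-\mathfrak s$, and hence $f'(x)\to-\mathfrak s$.

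Suppose $f'(x)=-\mathfrak s$. Then $f(x+1)=f(x)-\mathfrak s$. Take a normalised Weyl sequence $\Psi_n$ for $H_1-(x+1)S^3$ at the bottom of its spectrum. It is bounded in graph norm and satisfies $\langle\Psi_n,S^3\Psi_n\rangle\to\mathfrak s$. For $Z=\mathfrak s-S^3$ this gives $Z\Psi_n\to0$ and $\sum_a\|ZS^a\Psi_n\|^2\to\mathfrak s$. This contradicts the uniformity in 3). ∎

## 3 Construction of $T$

We lift (2.2) to a space of normal-ordered kernels. After rescaling it becomes an evolution equation with one unstable and two neutral directions.

### 3.1 Kernels and their products

Let $\mathfrak k=H^{-1}(\mathbb R)\otimes\mathbb C^{\mathcal I}$, where $H^{-1}$ is dual to the norm $\|f\|_{H^1}^2=\int|f|^2+|f'|^2$. The variable in $\mathbb R$ is imaginary time. Let $\mathfrak k_\ell$ be the subspace of elements supported in $[0,\ell]$. For a form factor $\zeta$ and $u\in\mathfrak k_\ell$, set
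$$
\psi^+(u)=\sum_ia^*_{\bar i}\big(\zeta(k)\,u_i(e^{-k\,\cdot})\big),\qquad \psi^-(u)=\sum_ia_i\big(\zeta(k)\,u_i(e^{-k(\ell-\cdot)})\big).
$$
Let $\mathcal E_\ell=\operatorname{End}(\mathbb C^{2\mathfrak s+1})\otimes\bigwedge\mathfrak k_\ell$, with the Hilbert–Schmidt and Fock space norms. Define
$$
\mathrm{op}_\ell^\zeta(Z\otimes u_1\wedge\dots\wedge u_n)=Z\otimes\sum_{I\subset\{1,\dots,n\}}\operatorname{sgn}(I,I^c)\prod_{m\in I}\psi^+(u_m)\;e^{-\ell H_0}\prod_{m\notin I}\psi^-(u_m). \tag{3.1}
$$
This is a normal-ordered product of fields inserted into a time interval of length $\ell$.

Let $\xi_i$ be the standard basis of $\mathbb C^{\mathcal I}$. For a $2\times2$ matrix $F$ write $[F]=\sum F_{\alpha\beta}\,\delta_0\xi_{-\alpha m}\wedge\delta_0\xi_{+\beta m}$. The element $v=\sum_aS^a\otimes[\mathsf t^a]$ of $\mathcal E_0$ represents $S\cdot J$.

The group $SU(2)\times U(K)$ acts on the $\xi_{-\alpha m}$ by its defining representation, on the $\xi_{+\alpha m}$ by the conjugate one, and on $Z$ by spin rotations. We add the particle–hole map $\xi_{\pm1m}\mapsto\xi_{\mp2m}$, $\xi_{\pm2m}\mapsto-\xi_{\mp1m}$, and componentwise complex conjugation. An element is called *invariant* if all these maps fix it. They preserve the pairing of $\xi_i$ with $\xi_{\bar i}$, so they commute with every operation below.

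Invariant elements have even degree, and those of degree zero are real numbers. **The invariant elements of degree two in $\mathcal E_0$ are the real multiples of $v$.** Indeed, $SU(2)\times U(K)$ leaves only $v$ and $1\otimes[1]$, and the particle–hole map fixes the first and reverses the sign of the second.

**Definition 3.1.** Let $p=8Nm_0^2$. A *kernel* is a vector measure $w=u(\ell)\nu(\mathrm d\ell)$ on $[0,\infty)$, with $\nu\ge0$ and $u(\ell)\in\mathcal E_\ell$ invariant, such that
$$
\|w\|=\int(1+\ell)^p\|u(\ell)\|\,\nu(\mathrm d\ell)<\infty .
$$
We denote by $\mathcal K$ the real Banach space of kernels that have a Lebesgue density. For $\mu\ge0$ we set $\mathrm{Op}^{\zeta,\mu}(w)=\int e^{-\mu\ell}\mathrm{op}^\zeta_\ell(u(\ell))\,\nu(\mathrm d\ell)$.

We regard $v$ as a point mass at $\ell=0$. For a gap $s\ge0$, define the contraction operator on $\mathcal E_\ell\otimes\mathcal E_{\ell'}$ by
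$$
\Sigma=\sum_i\int_0^\infty\zeta(k)^2e^{-sk}\;\overleftarrow\partial_i\big(e^{-k(\ell-\cdot)}\big)\otimes\overrightarrow\partial_{\bar i}\big(e^{-k\,\cdot}\big)\,\mathrm dk .
$$
Here $\overleftarrow\partial_i(f)$ and $\overrightarrow\partial_i(f)$ are the right and left interior products with the functional $u\mapsto u_i(f)$.

The product $u\star_s^\zeta u'\in\mathcal E_{\ell+s+\ell'}$ is obtained from $e^\Sigma(u\otimes u')$ by translating the second factor by $\ell+s$ and then taking the matrix and wedge product. It extends bilinearly to kernels. Wick's theorem and the pull-through formula give
$$
\mathrm{Op}^{\zeta,\mu}(w)\,e^{-s(H_0+\mu)}\,\mathrm{Op}^{\zeta,\mu}(w')=\mathrm{Op}^{\zeta,\mu}(w\star_s^\zeta w'). \tag{3.2}
$$
For the cutoffs $\zeta=\chi_\Lambda$, this passes from finite sums to all kernels by Lemma B.1 and the following bound, which is proved in Appendix A.

**Theorem 3.2.** *Let $0\le s\le1$, and let $\zeta,\zeta'$ both satisfy $|\zeta|\le m_0$ and $\int(1+k)\zeta^2e^{-sk}\mathrm dk\le m_1$. Then, with constants depending on $m_1$,*
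$$
\|w\star^\zeta_sw'\|\lesssim\|w\|\|w'\|,\qquad \|w\star^\zeta_sw'-w\star_s^{\zeta'}w'\|\lesssim\|w\|\|w'\|\int|\zeta^2-\zeta'^2|\,e^{-sk}\Big(k+\frac1k\Big)\mathrm dk .
$$

We identify a kernel of degree zero with its Laplace transform $m(x)$, and write $mw$ and $wm$ for products with gap zero. No contraction occurs in these, and their norms are at most $\|m\|\|w\|$. For example, $r$ has density $e^{-\ell}$, and $xr=1-r$. With $r_\tau=r(\tau\,\cdot)$, the quotients $r_\tau/r_s=\frac s\tau+(1-\frac s\tau)r_\tau$ are uniformly bounded kernels for $0\le s\le\tau\le1$.

We now define rescaling. For $L=e^t\ge1$ let $(\mathsf d_Lu)(f)=L^{-1/2}u(f(\cdot/L))$. Let $\mathsf D_Lw$ be $L$ times the image of the measure $\Gamma(\mathsf d_L)w$ under $\ell\mapsto\ell/L$. Then $\mathsf D_Lv=v$, and (3.1) gives
$$
LU_L\mathrm{Op}^{\zeta,\mu}(w)U_L^*=\mathrm{Op}^{\zeta(\cdot/L),L\mu}(\mathsf D_Lw). \tag{3.3}
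$$
The formula
$$
\mathsf S_tw=q_L(\mathsf D_Lw)q_L,\qquad q_L=r/r_{1/L},
$$
defines a strongly continuous semigroup on $\mathcal K$. The kernels
$$
\mathsf e=r^2,\qquad \mathsf h=xr^2,\qquad \mathsf j=rvr
$$
are eigenvectors, with eigenvalues $e^t$, $1$ and $1$.

The dual functionals are as follows. If $w_0(x)$ is the part of degree zero of $w$, we set
$$
(1+x)^2w_0(x)=\pi_e(w)+\pi_h(w)\,x+O(x^2)\qquad(x\to0^+).
$$
In the part of degree two, apply $\mathsf pu=u(1)\delta_0$ to both factors and integrate over $\ell$. By invariance the result is a multiple $\pi_j(w)v$ of $v$. We have $\pi_e\mathsf S_t=e^t\pi_e$, $\pi_h\mathsf S_t=\pi_h$, $\pi_j\mathsf S_t=\pi_j$, and
$$
\pi_j(mw)=\pi_j(wm)=m(0)\pi_j(w). \tag{3.4}
$$
Let $\Pi w=w-\pi_e(w)\mathsf e-\pi_h(w)\mathsf h-\pi_j(w)\mathsf j$. The next lemma is also proved in Appendix A.

**Lemma 3.3.** *For $t\ge0$ we have $\|\mathsf S_t\Pi\|\lesssim e^{-t/2}$.*

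### 3.2 The flow for $T$

In units where $\Lambda=1$, equation (2.2) for $r(\tau A)W_\tau r(\tau A)$ corresponds, for $0<\tau\le1$, to
$$
\tilde w_\tau=r_\tau(\lambda v+E_0)r_\tau-\kappa\int_0^\tau\frac{r_\tau}{r_s}\big(\tilde w_s\star_s^\chi\tilde w_s\big)\frac{r_\tau}{r_s}\,\mathrm ds . \tag{3.5}
$$
For small $\lambda$ and $|E_0|\le\lambda$, Theorem 3.2 and Picard iteration give a solution with $\|\tilde w_\tau\|\lesssim\lambda$. It depends continuously on $E_0$, and
$$
\tilde w_1=\lambda\mathsf j+E_0\mathsf e+O(\lambda^2). \tag{3.6}
$$
For $\tau=e^t\ge1$ we rescale to unit length and solve
$$
w(t)=\mathsf S_t\tilde w_1+\int_0^t\mathsf S_{t-s}Q_s(w(s),w(s))\,\mathrm ds,\qquad Q_t(w,w')=-\kappa\,w\star_1^{\chi(e^{-t}\cdot)}w' . \tag{3.7}
$$
Let $Q_\infty$ be the product with $\zeta=1$. By Theorem 3.2, the bilinear maps $Q_t$ are uniformly bounded and continuous in $t$, and $\|Q_t-Q_\infty\|\lesssim e^{-\theta t}$. So (3.7) is locally well posed in $\mathcal K$, and a solution continues as long as it stays bounded.

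We first compute the lowest orders. Define
$$
b_t=\int_0^\infty\chi(e^{-t}k)^2\phi(k)^2\mathrm dk,\qquad \beta_t(y)=\pi_j\big(Q_t(\mathsf j,y)+Q_t(y,\mathsf j)\big),
$$
$$
\mathcal Yq=\int_0^\infty\mathsf S_t\Pi q\,\mathrm dt-\pi_e(q)\mathsf e .
$$
Note that $\underline b:=\inf_{t\ge0}b_t>0$ and $b_t=1+O(e^{-\theta t})$.

**Lemma 3.4.** *Let $w_c=g\mathsf j+z\mathsf h$.*

a) *We have $\pi_jQ_t(\mathsf h,\cdot)=\pi_jQ_t(\cdot,\mathsf h)=0$ and $\pi_jQ_t(\mathsf j,\mathsf j)=b_t$. Moreover $\pi_hQ_t(w_c,w_c)=\gamma_tg^2$, where $\gamma_t=\frac K2\mathfrak c+O(e^{-\theta t})$.*

b) *If $E_0=O(\lambda^2)$, then $\pi_j(\tilde w_1)=\lambda+\lambda^2\int_{-\infty}^0b_t\,\mathrm dt+O(\lambda^3)$.*

c) $\beta_\infty\big(\mathcal YQ_\infty(w_c,w_c)\big)=\frac K2(\mathfrak c-1)g^2-gz$.

*Proof.* A contraction over the distance $s$ gives the factor $c(s)=\int\zeta^2e^{-sk}\mathrm dk$. After applying $\mathsf p$, the single contractions of $[F]$ with $[F']$ give $c(s)[FF'-F'F]$. The double contraction gives $c(s)^2K\operatorname{tr}(FF')$.

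We have $\sum S^aS^b\otimes(\mathsf t^a\mathsf t^b-\mathsf t^b\mathsf t^a)=-\sum S^a\otimes\mathsf t^a$. So two copies of $v$ at distance $s$ have $\pi_j=-c(s)$, and their part of degree zero is $\frac K2\mathfrak c\,c(s)^2e^{-sx}$. In particular
$$
\pi_jQ_t(\mathsf j,m\mathsf j)=\pi_jQ_t(\mathsf jm,\mathsf j)=\int_0^\infty\chi(e^{-t}k)^2\phi(k)^2m(k)\,\mathrm dk. \tag{3.8}
$$
The kernels $Q_t(\mathsf j,\mathsf h)=-\mathsf j\,x\phi^2$ and $Q_t(\mathsf h,\mathsf j)=-x\phi^2\,\mathsf j$ have degree two, and $Q_t(\mathsf h,\mathsf h)=-x^2r^2\phi^2$. Together with (3.4) and (2.1), this proves a).

One iteration of (3.5) gives the coefficient $\int_0^1\int\chi(k)^2\phi(sk)^2\mathrm dk\,\mathrm ds=\int_{-\infty}^0b_t\,\mathrm dt$ for $\lambda^2$. This proves b).

For c) we have $c(s)=1/s$. Consider three copies of $v$, with spin indices $a,b,c$ and consecutive distances $s,s'$. Let $\mathcal G(s,s')$ be $\pi_j$ of their product. It comes from the terms with two contractions. We use
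$$
\sum_aS^aS^bS^a=(\mathfrak c-1)S^b,\qquad \mathsf t^a\mathsf t^b\mathsf t^c+\mathsf t^c\mathsf t^b\mathsf t^a=\tfrac12\big(\delta^{ab}\mathsf t^c+\delta^{bc}\mathsf t^a-\delta^{ac}\mathsf t^b\big).
$$
Suppose first that the two contractions form a chain through all three vertices. The chains centred at the second, first and third vertex contribute
$$
\frac{\mathfrak c+1}{2ss'}-\frac{\mathfrak c-1}{2s(s+s')}-\frac{\mathfrak c-1}{2s'(s+s')}=\frac1{ss'} .
$$
Otherwise both contractions join the same pair of vertices. Altogether,
$$
\mathcal G(s,s')=\frac1{ss'}+\frac K2\Big(\frac{\mathfrak c}{s^2}+\frac{\mathfrak c}{s'^2}+\frac{\mathfrak c-1}{(s+s')^2}\Big).
$$

By Lemma 3.3, every $q\in\mathcal K$ has a unique decomposition $\beta_\infty(\mathsf S_tq)=c_1e^t+c_2+f(t)$ with $f(t)\to0$. In terms of it, $\beta_\infty(\mathcal Yq)=\int_0^\infty f-c_1$. We apply this to the three parts of $Q_\infty(w_c,w_c)$, writing $\epsilon=e^{-t}$.

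For $q=Q_\infty(\mathsf j,\mathsf j)$, using $\int\rho=\kappa$ and (2.1),
$$
\begin{aligned}
\beta_\infty(\mathsf S_tq)&=2\epsilon\iint\rho(s)\rho(s')\,\mathcal G(s,\epsilon s')\,\mathrm ds\,\mathrm ds'\\
&=2+K\mathfrak c\kappa\kappa_1(\epsilon+\epsilon^{-1})+K(\mathfrak c-1)\iint\frac{\epsilon\,\rho(s)\rho(s')}{(s+\epsilon s')^2}\,\mathrm ds\,\mathrm ds'.
\end{aligned}
$$
The contributions of $\epsilon$ and $\epsilon^{-1}$ in the second term cancel. Integrating the last term with respect to $\mathrm d\epsilon/\epsilon$ and symmetrising in $s,s'$, we get
$$
\beta_\infty(\mathcal Yq)=K(\mathfrak c-1)\iint\frac{\rho(s)\rho(s')}{s(s+s')}=K(\mathfrak c-1)\iint\frac{\rho(s)\rho(s')}{2ss'}=\frac K2(\mathfrak c-1).
$$

For $q=Q_\infty(\mathsf j,\mathsf h)+Q_\infty(\mathsf h,\mathsf j)$, formulas (3.4) and (3.8) give $\beta_\infty(\mathsf S_tq)=-2\int\phi(k)^2\,\epsilon k\,\phi(\epsilon k)^2\mathrm dk$. Hence $\beta_\infty(\mathcal Yq)=-2\int\phi^2\Phi=-1$.

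For $q=Q_\infty(\mathsf h,\mathsf h)$ we have $\beta_\infty(\mathsf S_tq)=0$ by (3.4). ∎

We write a solution of (3.7) as
$$
w=g\mathsf j+z\mathsf h+y,\qquad y=\varepsilon\mathsf e+w^\perp,\qquad w^\perp=\Pi w .
$$
By Lemma 3.4 a),
$$
\begin{aligned}
\dot g&=b_tg^2+g\beta_t(y)+\pi_jQ_t(y,y),\\
\dot z&=\gamma_tg^2+\pi_h\big(Q_t(w,y)+Q_t(y,w)-Q_t(y,y)\big),\\
\dot\varepsilon&=\varepsilon+\pi_eQ_t(w,w),\\
w^\perp(t)&=\mathsf S_tw^\perp(0)+\int_0^t\mathsf S_{t-s}\Pi Q_s(w,w)\,\mathrm ds .
\end{aligned} \tag{3.9}
$$

**Theorem 3.5.** *Let $g_*>0$ be sufficiently small. For $0<\lambda\le g_*/2$ there are $E_0=O(\lambda^2)$ and $t_*\asymp1/\lambda$ such that (3.7) has a solution on $[0,t_*]$ with the following properties.*

a) *We have $g(t_*)=g_*$ and $\varepsilon(t_*)=0$. With constants independent of $g_*$,*
$$
g(t)\asymp(1/g_*+t_*-t)^{-1},\qquad |z|\lesssim g,\qquad \|y\|\lesssim g^2 .
$$

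b) *As $\lambda\to0$, $w(t_*+t)$ converges locally uniformly in $t\le0$. The limit $w_\infty(t)$ is the same for both cutoffs.*

c) *As $\lambda\to0$, $e^{t_*}T_{\rm K}(1,\lambda)$ converges to a number $M_*\in(0,\infty)$, which is the same for both cutoffs.*

*Proof.* **a) Choice of the energy.** We choose constants $C_1$, $C_2$ and $g_*$, in this order. The letter $C$ denotes constants independent of all three. Let $|E_0|\le2C_2\lambda^2$, and let $t(E_0)$ be the first time at which $g\ge g_*$ or $|\varepsilon|\ge C_2g^2$.

Consider an initial interval before this time on which $|z|\le C_1g$ and $\|w^\perp\|\le C_2g^2$. If $g_*$ is small, (3.9) gives there
$$
\tfrac12\underline b\,g^2\le\dot g\le Cg^2,\qquad |\dot z|\le Cg^2,\qquad \|Q_t(w,w)\|\le C(1+C_1)^2g^2 . \tag{3.10}
$$
So $g$ increases. With (3.6) and Lemma 3.3 we obtain $|z|\le Cg$ and $\|w^\perp\|\le C(1+C_1)^2g^2$. For suitable $C_1,C_2$ these bounds strictly improve the assumed ones. They therefore hold up to the time $t(E_0)$, which is finite by (3.10).

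If $|\varepsilon|=C_2g^2$ at this time, then
$$
\frac{\mathrm d}{\mathrm dt}\big(|\varepsilon|-C_2g^2\big)\ge\big(C_2-C(1+C_1)^2-CC_2g_*\big)g^2>0 .
$$
Both boundaries are thus crossed transversally, and $t(E_0)$ and $\varepsilon(t(E_0))$ are continuous in $E_0$.

For $E_0=\pm2C_2\lambda^2$, (3.6) gives $t(E_0)=0$ and $\pm\varepsilon(0)>0$. Hence $\varepsilon(t(E_0))=0$ for some $E_0$, and the exit then occurs at $g=g_*$. Set $t_*=t(E_0)$. Integrating (3.10) gives the bounds on $g$ and $t_*$.

**b) Convergence.** Take two such solutions $w,w'$, possibly with different cutoffs, and shift time so that both end at $t=0$. Let $[-t_1,0]$ be their common interval, and let $\Delta$ denote differences. Put
$$
\bar g(t)=(1/g_*+|t|)^{-1},\qquad \delta=\bar g(-t_1),\qquad \eta(t)=e^{-\theta(t+t_1)},\qquad d=\delta+\sup_{[-t_1,0]}\|\Delta w\| .
$$
Constants in this step are independent of $g_*$. The two bilinear maps differ by $O(\eta)$. Since $\bar g(s)\le(1+|t-s|)\bar g(t)$, we have $\eta\bar g\lesssim\delta\eta^{1/2}$.

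Integrate the equation for $w^\perp$ forwards from $-t_1$, and the equation for $\varepsilon$ backwards from $0$. This gives
$$
\|\Delta y(t)\|\lesssim\delta^2+\int_{-t_1}^0e^{-|t-s|/2}\big(\bar g\,d+\eta\bar g^2\big)(s)\,\mathrm ds\lesssim d\,\bar g(t).
$$
Dividing the first line of (3.9) by $g^2$, we get
$$
\Big|\frac{\mathrm d}{\mathrm dt}\Delta(1/g)\Big|\lesssim\eta+\frac{\|\Delta y\|}{\bar g}+|\Delta g|\lesssim\eta+d .
$$
Now $\Delta g(0)=0$ and $\int_t^0\eta\lesssim\eta(t)\lesssim\delta/\bar g(t)$. So $|\Delta(1/g)|\lesssim d/\bar g$, that is, $|\Delta g|\lesssim d\,\bar g$.

The second line of (3.9) then gives $|\Delta\dot z|\lesssim(d+\eta)\bar g^2$. As $|\Delta z(-t_1)|\lesssim\delta$, we obtain $|\Delta z|\lesssim\delta+d\,g_*$.

Altogether $d\lesssim\delta+g_*d$. For small $g_*$ this means $d\lesssim\delta\le1/t_1$, which proves b). We now fix $g_*$, and constants may depend on it.

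**c) The Kondo temperature.** We return to unshifted time. Let $w_c=g\mathsf j+z\mathsf h$. Since $\|\dot w_c\|+\|y\|\lesssim g^2$,
$$
\big\|Q_s(w(s),w(s))-Q_\infty(w_c(t),w_c(t))\big\|\lesssim(1+|t-s|)^4\big(g(t)^3+e^{-\theta s}g(t)^2\big).
$$
Insert this into the formula for $w^\perp(t)$ and into $\varepsilon(t)=-\int_t^{t_*}e^{t-s}\pi_eQ_s(w,w)\,\mathrm ds$. The initial value and the missing tails of the integrals are $O(e^{-t/2}g^2)$ and $O(e^{t-t_*}g^2)=O(g^3)$. Therefore
$$
y=\mathcal YQ_\infty(w_c,w_c)+O(g^3+e^{-\theta t}g^2).
$$
By Lemma 3.4, equations (3.9) become
$$
\begin{aligned}
\dot g&=b_tg^2+\tfrac K2(\mathfrak c-1)g^3-g^2z+O(g^4+e^{-\theta t}g^3),\\
\dot z&=\tfrac K2\mathfrak c\,g^2+O(g^3+e^{-\theta t}g^2).
\end{aligned}
$$
Consider $\Upsilon=(1+z)/g-\frac K2\log g$. In its derivative the terms linear in $g$ and $z$ cancel, and
$$
\dot\Upsilon+b_t=O(g^2+e^{-\theta t}g).
$$
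The integral of the right side over $[0,t_*-t_2]$ is $O(1/t_2+\lambda)$. On $[t_*-t_2,t_*]$ the left side converges uniformly, by b) and (3.9). The value $\Upsilon(t_*)$ converges too. Hence $\Upsilon(0)-\int_0^{t_*}b_t\,\mathrm dt$ has a finite limit, the same for both cutoffs.

By (3.6) and Lemma 3.4 b), this quantity equals
$$
\frac1\lambda-\frac K2\log\lambda-\int_{-\infty}^{t_*}b_t\,\mathrm dt+O(\lambda).
$$
Finally, by dominated convergence,
$$
\int_{-\infty}^{t_*}b_t\,\mathrm dt=\int_0^\infty\chi(k)^2\Phi(e^{t_*}k)\frac{\mathrm dk}k=t_*+\log c_\chi+c_\phi+o(1),
$$
where $c_\phi$ depends only on $\phi$. So $t_*+\log T_{\rm K}(1,\lambda)$ has a finite limit, the same for both cutoffs. ∎

### 3.3 Proof of Proposition 2.3

Let $M\le M_0<M_*$, and drop the index $n$. Since $T_{\rm K}$ is bounded and $\Lambda\to\infty$, we have $\lambda\to0$. Theorem 3.5 c) gives
$$
\Lambda e^{-t_*}\to M/M_*<1. \tag{3.11}
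$$
So for large $n$, the solution $w(t)$ is defined up to $t=\log\Lambda$.

Set $\mathrm{Op}_\tau(w)=\tau^{-1}U_\tau^*\mathrm{Op}^{\chi_{\Lambda\tau},\tau}(w)U_\tau$. By (3.2) and (3.3),
$$
\mathrm{Op}_\tau(mwm')=m(\tau A)\mathrm{Op}_\tau(w)m'(\tau A),\qquad \mathrm{Op}_{L\tau}(\mathsf D_Lw)=\mathrm{Op}_\tau(w),
$$
$$
\mathrm{Op}_\tau(w\star_s^{\chi_{\Lambda\tau}}w')=\tau\,\mathrm{Op}_\tau(w)e^{-s\tau A}\mathrm{Op}_\tau(w'),\qquad \mathrm{Op}_\tau(v)=S\cdot J_\Lambda .
$$
Let $V=\lambda S\cdot J_\Lambda+\Lambda E_0$, and define
$$
\widetilde W_\tau=\begin{cases}\mathrm{Op}_{1/\Lambda}(\tilde w_{\Lambda\tau}),&0<\tau\le1/\Lambda,\\ \mathrm{Op}_\tau\big(w(\log\Lambda\tau)\big),&1/\Lambda\le\tau\le1 .\end{cases}
$$
For fixed $\Lambda$ this family is uniformly bounded, by Lemma B.1. Equations (3.5) and (3.7) now read
$$
\widetilde W_\tau=r_\tau(A)Vr_\tau(A)-\kappa\int_0^\tau\frac{r_\tau}{r_s}(A)\,\widetilde W_se^{-sA}\widetilde W_s\,\frac{r_\tau}{r_s}(A)\,\mathrm ds .
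$$
The operators $r_\tau(A)W_\tau r_\tau(A)$ solve the same equation. By Grönwall's inequality the two agree as long as $W_\tau$ exists. Hence $T_{n,\tau}=\kappa\,e^{-\tau A/2}\widetilde W_\tau e^{-\tau A/2}$.

For $\tau\ge1/\Lambda$, Lemma B.1 and Theorem 3.5 a) give
$$
\tau\|T_{n,\tau}\|\lesssim g(\log\Lambda\tau)\lesssim(1+|\log\tau|)^{-1}.
$$
For $\tau\le1/\Lambda$ we have $\tau\|T_{n,\tau}\|\lesssim\lambda\Lambda\tau$. This obeys the same bound, because $\lambda\lesssim1/\log\Lambda$. By Lemma 2.2, $W_\tau$ exists on $[0,1]$.

If $M=0$, then $w(\log\Lambda\tau)\to0$ by (3.11), and so $T_{n,\tau}\to0$. If $M>0$, then $w(\log\Lambda\tau)\to w_\infty(\log(\tau M/M_*))$. By Lemma B.1, $T_{n,\tau}$ converges in norm to the operator $T_\tau$ given by this kernel with $\zeta=1$. Decreasing $M_0$ makes $\|T_1\|<1$.

Let $g_\tau$ and $z_\tau$ be the coordinates of this kernel. Its decomposition $g_\tau\mathsf j+z_\tau\mathsf h+O(g_\tau^2)$ gives the expansion in b). Finally, integrating $\frac{\mathrm d}{\mathrm dt}(1/g)=-b_t+O(g)$ back from $t_*$ and letting $\lambda\to0$ gives $g_\tau|\log\tau|\to1$. ∎

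## A Products and scaling in $\mathcal K$

Let $u\in H^{-1}$ be supported in $[0,\ell]$. Then $u(f)$ depends only on $f|_{[0,\ell]}$. Extending $f$ by decaying exponentials shows that
$$
|u(f)|\le\|u\|\,\|f\|_\ell,\qquad \|f\|^2_\ell=|f(0)|^2+|f(\ell)|^2+\int_0^\ell\big(|f|^2+|f'|^2\big). \tag{A.1}
$$
The functions $e^{-k\,\cdot}$ and $e^{-k(\ell-\cdot)}$ have squared norm at most $n_\ell(k)^2:=2+k+\min\{\ell,1/k\}$.

Let $\ell\le\ell'$. For $k\ge1$ we have $n_\ell n_{\ell'}\le2(1+k)$, and for $k\le1$ we have $n_\ell n_{\ell'}\le4\min\{\sqrt{(1+\ell)/k},1/k\}$. Under the hypotheses of Theorem 3.2 this gives
$$
\int_0^\infty\zeta^2e^{-sk}n_\ell n_{\ell'}\,\mathrm dk\le2m_1+8m_0^2+4m_0^2\log(1+\min\{\ell,\ell'\}). \tag{A.2}
$$

*Proof of Theorem 3.2.* The norm of an interior product is the norm of the corresponding functional. So $\|\Sigma\|$ is at most $N$ times the right side of (A.2), and
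$$
e^{\|\Sigma\|}\lesssim(1+\min\{\ell,\ell'\})^p.
$$

The wedge product is $\Gamma(\iota)$, where $\iota(u\oplus u')=u+u'$ and the support of $u$ lies to the left of that of $u'$. The scalar product of $H^{-1}$ has the integral kernel $\frac12e^{-|t-t'|}$, so for such pairs
$$
\langle u,u'\rangle=\tfrac12\sum_i\overline{u_i(e^{\,\cdot})}\,u_i'(e^{-\cdot}).
$$
This form has rank at most $N$. Thus $\iota^*\iota\le2$ has at most $N$ eigenvalues above one, and $\|\Gamma(\iota)\|\le2^{N/2}$.

The first bound now follows from
$$
(1+\ell+s+\ell')(1+\min\{\ell,\ell'\})\le2(1+\ell)(1+\ell').
$$
For the second, use $\|e^\Sigma-e^{\Sigma'}\|\le\|\Sigma-\Sigma'\|\,e^{\max\{\|\Sigma\|,\|\Sigma'\|\}}$ and $n_\ell n_{\ell'}\le2(k+1/k)$. ∎

*Proof of Lemma 3.3.* By duality, $\|\mathsf d_L\|\le1$ for $L\ge1$. We also have
$$
\|f(\cdot/L)\|_\ell^2\le(2+\ell)\|f\|_{H^1}^2,\qquad \|f(\cdot/L)-f(0)\|_\ell^2\le(1+\ell)^2L^{-1}\|f\|^2_{H^1}.
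$$
By (A.1), the following hold on $\mathfrak k_\ell$:
$$
\|\mathsf d_L\|,\ \|\mathsf d_L\mathsf p\|\le\sqrt{(2+\ell)/L},\qquad \|\mathsf d_L(1-\mathsf p)\|\le(1+\ell)/L,\qquad \mathsf d_L\mathsf p=L^{-1/2}\mathsf p. \tag{A.3}
$$
By linearity it suffices to treat a point mass $w=u\,\delta_\ell$ with $\|u\|=1$. We must show that
$$
\|\mathsf S_tw-L\pi_e(w)\mathsf e-\pi_h(w)\mathsf h-\pi_j(w)\mathsf j\|\lesssim L^{-1/2}(1+\ell)^p,\qquad L=e^t .
$$
Note that $|\pi_e(w)|\lesssim1$ and $|\pi_h(w)|+|\pi_j(w)|\lesssim1+\ell$. If $\ell>L$, then $\|\mathsf S_tw\|\lesssim L(\ell/L)^p$, and each of the four terms obeys the bound separately. Now let $\ell\le L$.

*Degree four or more.* By (A.3), $\|\mathsf S_tw\|\lesssim(1+\ell)^2/L$.

*Degree two.* By (A.3),
$$
\mathsf D_Lw=\pi_j(w)\,v\,e^{-\ell x/L}+O\big((1+\ell)^{3/2}L^{-1/2}\big).
$$
We conclude using $\|q_L-r\|\lesssim1/L$ and the fact that $(1-e^{-\ell x/L})r=xr\int_0^{\ell/L}e^{-sx}\mathrm ds$ has norm $O(\ell/L)$.

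*Degree zero.* Take $u=1$. Then $\pi_e(w)=1$, $\pi_h(w)=2-\ell$ and $\mathsf S_tw=Lr^2(1+x/L)^2e^{-\ell x/L}$. By Taylor's formula the difference equals
$$
L(xr)^2\Big(\int_0^{\ell/L}\Big(\frac{\ell-2}L-s\Big)e^{-sx}\mathrm ds+L^{-2}e^{-\ell x/L}\Big),
$$
which has norm $O((1+\ell)^2/L)$. ∎

## B Operator bounds

**Lemma B.1.** *Let $|\zeta|\le m_0$ and $\mu\ge0$. The following hold for kernels $w$, invariant or not.*

a) *If $\int(1+k)\zeta^2\mathrm dk\le m_1$, then $\|\mathrm{Op}^{\zeta,\mu}(w)\|\lesssim\|w\|$, with a constant depending on $m_1$.*

b) *The operator $e^{-H_0/2}\mathrm{Op}^{\zeta,\mu}(w)e^{-H_0/2}$ is defined for every $\zeta$ bounded by $m_0$, and has norm $O(\|w\|)$ uniformly in $\zeta$ and $\mu$. It converges in norm if $\zeta$ converges pointwise.*

*Proof.* Let $(u_n)$ be an orthonormal basis of $\mathfrak k_\ell$, and put $x_n=\|\psi^+(u_n)\|+\|\psi^-(u_n)\|$. By (3.1), the operator corresponding to $\bigwedge_{n\in I}u_n$ has norm at most $\prod_{n\in I}x_n$. The Cauchy–Schwarz inequality in the sum over $I$ gives
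$$
\|\mathrm{op}^\zeta_\ell(u)\|\lesssim\|u\|\prod_n(1+x_n^2)^{1/2}\le\|u\|\exp\Big(\frac12\sum_nx_n^2\Big).
$$
By Parseval's identity and (A.1), $\frac12\sum_nx_n^2\le2N\int\zeta^2n_\ell^2\,\mathrm dk$. Inequality (A.2) bounds the exponential by a multiple of $(1+\ell)^p$. Integration over $\ell$ proves a).

For b), pull the factors $e^{-H_0/2}$ to the middle of (3.1). This replaces $\zeta$ by $\zeta e^{-k/2}$ and $e^{-\ell H_0}$ by $e^{-(\ell+1)H_0}$. The resulting expression defines the operator, and the argument for a) applies with $m_1=2m_0^2$.

Under pointwise convergence of $\zeta$, each $\psi^\pm(u_n)$ in this expression converges in norm. Convergence extends to finite sums, to all of $\mathcal E_\ell$ by the uniform bound, and to kernels by dominated convergence. ∎

## References

[1] A. A. Abrikosov, A. A. Migdal. On the theory of the Kondo effect. *J. Low Temp. Phys.* 3 (1970), 519.

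[2] B. Alvarez, J. S. Møller. Ultraviolet renormalisation of a quantum field toy model II. arXiv:2312.10496.

[3] P. W. Anderson. A poor man's derivation of scaling laws for the Kondo problem. *J. Phys. C* 3 (1970), 2436.

[4] P. W. Anderson, G. Yuval, D. R. Hamann. Exact results in the Kondo problem II. *Phys. Rev. B* 1 (1970), 4464.

[5] N. Andrei, K. Furuya, J. H. Lowenstein. Solution of the Kondo problem. *Rev. Mod. Phys.* 55 (1983), 331.

[6] V. Bach, M. Ballesteros, J. Fröhlich. Continuous renormalization group analysis of spectral problems in quantum field theory. arXiv:1308.0911.

[7] G. Benfatto, G. Gallavotti, I. Jauslin. Kondo effect in a fermionic hierarchical model. arXiv:1506.04381.

[8] M. C. Birse, J. A. McGovern, K. G. Richardson. A renormalisation-group treatment of two-body scattering. *Phys. Lett. B* 464 (1999), 169.

[9] J. Dimock, S. G. Rajeev. Multi-particle Schrödinger operators with point interactions in the plane. *J. Phys. A* 37 (2004), 9157.

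[10] P. Duch. Construction of Gross–Neveu model using Polchinski flow equation. arXiv:2403.18562.

[11] J. Feldman, J. Magnen, V. Rivasseau, R. Sénéor. A renormalizable field theory: the massive Gross–Neveu model in two dimensions. *Commun. Math. Phys.* 103 (1986), 67.

[12] K. Gawędzki, A. Kupiainen. Gross–Neveu model through convergent perturbation expansions. *Commun. Math. Phys.* 102 (1985), 1.

[13] J. Kondo. Resistance minimum in dilute magnetic alloys. *Prog. Theor. Phys.* 32 (1964), 37.

[14] J. Lampart. Hamiltonians for polaron models with subcritical ultraviolet singularities. arXiv preprint, March 2022.

[15] P. Nozières, A. Blandin. Kondo effect in real metals. *J. Physique* 41 (1980), 193.

[16] Yu. N. Ovchinnikov, A. M. Dyugaev. Current status of the Kondo problem. *Phys. Usp.* 44 (2001), 541.

[17] J. Polchinski. Renormalization and effective Lagrangians. *Nucl. Phys. B* 231 (1984), 269.

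[18] A. M. Tsvelick, P. B. Wiegmann. Exact results in the theory of magnetic alloys. *Adv. Phys.* 32 (1983), 453.

[19] K. G. Wilson. The renormalization group: critical phenomena and the Kondo problem. *Rev. Mod. Phys.* 47 (1975), 773.
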